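\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\up}{\underline{p}}

\begin{document}

\title{A Uniformly Strict Folk Theorem for Two Players with Private Monitoring and No Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Folk theorems for noisy private monitoring rely on communication or on exact indifference. We show that two players need neither. For generic stage games and generic monitoring structures with equally many signals for the two players, and at least as many signals as actions, every interior feasible payoff above the pure minmax is attained by a uniformly strict equilibrium when the players are patient. They use a public randomization device but send no messages. The strategies are pure finite automata, and one profile remains an equilibrium for all high discount factors and all nearby stage payoffs. The signals may be arbitrarily noisy, and their correlation may be weak or strong.

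JEL Classifications: C72, C73, D82
\end{abstract}

\section{Introduction}

When partners see only private and noisy evidence about each other, cooperation is hard to make robust. A player who has seen bad evidence must be willing to punish, although her partner has probably done nothing wrong. The known general folk theorems either let the players talk or make them exactly indifferent about punishing. Talk is unavailable in applications such as tacit collusion. Indifference can be destroyed by an arbitrarily small change in the payoffs or the discount factor.

McLean, Obara and Postlewaite \cite{mop} ask instead that every nontrivial deviation cost at least a fixed amount, whatever the history. They prove a folk theorem for such \emph{uniformly strict equilibria} with public cheap talk, under detectability and identifiability conditions. In this paper we prove a uniformly strict folk theorem for two players without cheap talk.

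We have two main results. The first (Theorem \ref{block}) constructs strict equilibria of a finite block game in which each player pays the other a transfer based on her private history. The second (Theorem \ref{folk}) delivers these transfers through continuation play, again with strict incentives, and yields the folk theorem.

The second step faces a regress. To pay a transfer, a player must act on her signals. She strictly prefers to do so only if her opponent rewards it, which requires him to act on his signals, and so on. Each stage appears to need more information than the last, with a smaller margin. We show that every such reward can be made to depend on a bounded number of periods. Rewards are then paid through a chain of rare random reviews that has bounded complexity and a constant margin.

The closest earlier work is Sugaya \cite{su}, who proves a generic two-player folk theorem without communication or public randomization. His equilibria use mixing and exact indifference, as does the belief-free approach of \cite{ev,ho1,p} and its extension to noisy monitoring in \cite{m2}. Robust constructions without communication have required monitoring that is almost public \cite{ho2,mm,mo}. On the negative side, Matsushima \cite{m1} and Cavounidis et al.\ \cite{cg} obtain anti-folk theorems for conditionally independent signals, and P\k{e}ski \cite{pe} obtains one for finite-past strategies under smooth payoff shocks. We know of no published strict folk theorem for general two-player games that covers generic monitoring without communication.

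We borrow several ideas. Blocks in which each player's state determines her opponent's payoff are from H\"orner and Olszewski \cite{ho1}. From Sugaya \cite{su} we take the ideas of making the opponent indifferent after an unusual history, of justifying punishment by rare perturbations of play, and of reporting histories through actions. Our contraction argument for signal frequencies adapts that of Cripps, Ely, Mailath and Samuelson \cite{cems}. The use of correlation to elicit private signals goes back to Cr\'emer and McLean \cite{cm} and, in repeated games, to Kandori and Matsushima \cite{km}.

\section{Preliminaries}

\subsection{Repeated Games with Private Monitoring}

\textbf{Stage Game}

\medskip
There are two players. We write $i$ (she) for either one and $j$ (he) for the other. The finite action set $A_i$ contains at least two actions, labeled $0$ and $1$. Expected stage payoffs are $g:A\to\mathbb R^2$. Player $i$ privately observes a signal in a set $S_i$, where $|S_1|=|S_2|=m$. The signal profile has distribution $p(\cdot|a)$, with marginals $p_i(\cdot|a)$. Let $V^*$ be the set of feasible payoffs that give each player at least her pure minmax payoff.

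\medskip
\noindent\textbf{Repeated Game}

\medskip
At the start of each period the players observe an independent uniform draw from a public randomization device. Otherwise each observes only her own actions and signals. We call these, over a given set of periods, her \emph{data} in those periods. Payoffs of the repeated game are discounted averages.

\subsection{Uniformly Strict Equilibrium}

\begin{definition}
A pure profile $\sigma$ is an \emph{$\eta$-uniformly strict equilibrium} if the following holds for each $i$, at every private history at which she has so far followed $\sigma_i$. Any continuation strategy that takes a current action other than the prescribed one lowers the expected discounted sum of her current and future stage payoffs by at least $\eta$.
\end{definition}

This is the requirement of \cite{mop}, imposed at private histories. We assume full support, so Bayes' rule determines beliefs. Replacing play after a player's own deviations by best replies then gives a sequential equilibrium with the same outcome. Let $E^\eta(\delta)$ be the set of payoffs of $\eta$-uniformly strict equilibria.

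\subsection{Conditions on Monitoring and Payoffs}

\begin{definition}
Monitoring is \emph{regular} if the following hold for each $i$.
\begin{itemize}
\item[(M1)] $\up:=\min_{s,a}p(s|a)>0$.
\item[(M2)] For each $a$, the $m\times m$ matrix $p(\cdot,\cdot|a)$ is invertible.
\item[(M3)] For each $a_j$, the vectors $p_j(\cdot|a_i,a_j)$, $a_i\in A_i$, are linearly independent.
\item[(M4)] For each $a_j$, no two of the vectors $p(s_i,\cdot|a_i,a_j)$, $(a_i,s_i)\in A_i\times S_i$, are proportional.
\item[(M5)] The $2m\times2m$ matrix with entry $p(s|a)$ in row $(a_1,s_1)$ and column $(a_2,s_2)$, for $a\in\{0,1\}^2$, is invertible.
\item[(M6)] When $a_i=0$, each signal of player $i$ has different probabilities under $a_j=0$ and $a_j=1$.
\end{itemize}
\end{definition}

Let $\Delta_j\subseteq\mathbb R^2$ be the span of the changes in $g$ caused by changing only player $j$'s action.

\begin{definition}
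The stage game has \emph{cross effects} if there are $e^1\in\Delta_1$ and $e^2\in\Delta_2$ with $e^1_2>|e^2_2|$ and $e^2_1>|e^1_1|$.
\end{definition}

\begin{lemma}\label{generic}
If $m\ge\max_i|A_i|$, regular monitoring structures form an open set of full measure. If $\mathrm{int}\,V^*\ne\emptyset$, the stage game has cross effects unless $g(a)$ is the sum of a function of $a_1$ and a function of $a_2$.
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

Some additive games also have cross effects, for example $g_i=ba_j-ca_i$ with $b>c>0$. From now on we assume regular monitoring and cross effects.

\section{Enforcement with Private Transfers}

\subsection{Dice and Slots}

By (M3), for each $a\in A_i$ there is a function $\chi_a(a_j,s_j)$ whose expectation is $1\{a_i=a\}$ under every action profile. Thus $\hat g_i=\sum_a g_i(a,a_j)\chi_a$ has the same expectation as $i$'s stage payoff.

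Given the action profiles in $k$ periods, let $f$ be a function of $i$'s signals in them. By (M2), some function of $j$'s signals has conditional expectation $f$ given her signals, and is bounded by $e^{O(k)}\|f\|$. We call it an \emph{estimator} of $f$. All norms are sup norms.

We often use the following consequence of independence across periods. If $j$'s later actions do not depend on his signals in some periods, then nothing $i$ sees later changes the law of those signals, given her own signals and the actions in those periods. Expectations of products of such functions, taken from disjoint periods, then factor.

To roll a \emph{die} with $M$ faces in $k$ periods, both players play $0$, and the roller counts modulo $M$ how often she sees a fixed signal $s^*$. Given the opponent's data, whatever he plays, the outcome is uniform up to an error $e^{-\Omega(k)}$. Indeed, by (M1) each nontrivial Fourier coefficient is a product of $k$ numbers of modulus bounded below $1$.

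\begin{lemma}\label{distinct}
Let $j$ follow a pure strategy for finitely many periods. Then different data of $i$ induce different beliefs about his signals. This remains true conditional on a given die of $j$ showing $0$, if $i$ plays $0$ during that die and it has more periods than faces.
\end{lemma}

\begin{proof}
Take two realizations of $i$'s data, and let $t$ be the last period in which they differ. As a function of $j$'s signals, the ratio of their joint probabilities is a product with one factor for each period up to $t$. Changing only $s_j^t$ changes only the last factor, which is nonconstant by (M4). This proves both claims unless $t$ belongs to the die.

In that case fix the signals before the die and fix $s\ne s^*$. Let $z_\tau$ be the change in the log ratio when $s$ is replaced by $s^*$ in period $\tau$ of the die. If the ratio were constant when the die shows $0$, the $z_\tau$ would sum to zero over every set of $M$ periods. They would then all vanish, making the factor of period $t$ constant.
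\end{proof}

A \emph{slot}, in which a speaker \emph{speaks} a bit $b$ to a listener, has $K+1$ periods. The listener first rolls a two-faced die in $K$ periods. Then the speaker plays $b$, and the listener plays the outcome $e$ of the die. Slots consist of ordinary stage-game actions.

\begin{lemma}\label{slot}
A slot has the following properties.
\begin{itemize}
\item[(a)] There are functions $Y_0,Y_1$ of the listener's data, bounded independently of $K$, such that $E[Y_{b'}\mid\text{speaker's data}]$ is within $e^{-\Omega(K)}$ of $1\{b=b'\}$.
\item[(b)] Given $b$, every function $f$ of the listener's data has an estimator based on the speaker's data, bounded by $e^{O(K)}\|f\|$.
\item[(c)] Different data of the speaker induce different beliefs about the listener's data.
\item[(d)] The likelihoods of the listener's data under the two bits differ by a factor of at most $1/\up$.
\end{itemize}
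\end{lemma}

\begin{proof}
Let $i$ be the speaker. By (M5) we can solve
\[
\sum_{e,s_j}p(s_i,s_j|b,e)\,Y_{b'}(e,s_j)=1\{b=b'\}\sum_e p_i(s_i|b,e)\qquad\text{for all }(b,s_i).
\]
This gives equality in (a) if $i$ regards $e$ as uniform, which she does up to $e^{-\Omega(K)}$. Given $b$, the joint law of the signals is the product of two matrices: the $K$-fold tensor power of $p(\cdot|0,0)$, tensored with an identity, and a block diagonal matrix with blocks $p(\cdot|b,e)$. Hence (M2) gives (b). Part (c) follows from Lemma \ref{distinct}. For (d), only the law of the last signal depends on $b$.
\end{proof}

Write $\ell$ for the listener's data. The \emph{veil} $W$ of a slot is the estimator of $1/\Pr(\ell|b)$ from part (b). If the bit and a variable $y$ are functions of the speaker's earlier data, then
\begin{equation}\label{veil}
E[yW\mid\ell]=E[y]/\Pr(\ell),
\end{equation}
where the right side uses the listener's belief before the slot. So the veil restores the sign that the expectation of $y$ had before the slot, and does not reduce its size. For several slots we multiply their veils.

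\subsection{The Block Game}

Fix $v\in\mathrm{int}\,V^*$ and subtract it from $g$, so that the target payoff is $0$. Each player has a private \emph{state} $x_i\in\{G,B\}$, which we identify with the bits $G=1$ and $B=0$.

\begin{lemma}\label{plans}
There are $\mu>0$ and periodic sequences of actions $(a_i^l(x))_{l\ge0}$, called \emph{plans} $x=G,B$, with the following properties. The average over $l$ of $g_i(a_1^l(x_1),a_2^l(x_2))$ exceeds $5\mu$ if $x_j=G$ and is below $-5\mu$ if $x_j=B$. Both minmax payoffs are below $-5\mu$.
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

The construction has parameters $\bar c,\theta,\beta,k,n,R,L,M,T$, which are fixed below. Put $K=\lceil\sqrt T\rceil$.

\medskip
\noindent\textbf{Timing}

\medskip
The game begins with a \emph{link}: two slots, in which player 1 and then player 2 speak their states. The link is followed by a \emph{block} with four parts.

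\begin{enumerate}
\item Each player in turn rolls two dice with $M$ faces, in $K$ periods each. The first fixes her \emph{tone} $\alpha$. Faces $0$ and $1$ give tones $1$ and $2$, and the other faces give tone $3$ in state $G$ and tone $0$ in state $B$. The second fixes her \emph{role}. Each role is assigned one face, and the remaining faces give main role $G$ if $\alpha\ge2$ and main role $B$ otherwise.
\item Each player in turn speaks a binary code of her role.
\item Each player in turn makes an \emph{announcement}, while the other plays $0$. She repeats the following $T$ times: roll a three-faced die in $k$ periods, then play $1$ if the outcome is less than $\alpha$ and $0$ otherwise.
\item There are rounds $0,\dots,L$, each made of $T$ \emph{groups}. In a group, each player rolls a die with $1/\beta$ faces in $k$ periods, and then there are $n$ \emph{play periods}, at positions $1,\dots,n$. After each round, player 1 and then player 2 speak the bits described below.
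\end{enumerate}
Let $N=nT(L+1)$ be the number of play periods.

\medskip
\noindent\textbf{Roles}

\medskip
A role specifies a plan, a rule for switching, and at most $R$ \emph{perturbed} rounds, with a position and an action for each. A player's \emph{base action} in round $l$ is given by her plan until she switches. From then on it is a pure action that minmaxes her opponent. She takes the base action in all play periods, with one exception. In a perturbed round, she takes the specified action at the specified position of each group in which her die shows $0$.

Let $a_i$ be her base action in an unperturbed round. The round \emph{rejects} $a_j$ if, for some position and some $a_j'$, her signals $s^1,\dots,s^T$ at that position satisfy
\begin{equation}\label{reject}
\sum_{\tau=1}^T\left[\frac{p_i(s^\tau|a_i,a_j')}{p_i(s^\tau|a_i,a_j)}-1\right]>\theta_T .
\end{equation}
These sums take polynomially many values. We choose $\theta_T\in[\theta T/2,\theta T]$ at distance at least $T^{-O(1)}$ from all of them.

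After round $l$ she speaks one bit for each plan $x$, position and $a_j'$, stating whether (\ref{reject}) holds for $a_j=a_j^l(x)$. After a perturbed round she speaks zeros. Plan $x$ is \emph{rejected} once one of its bits has been $1$.

The two \emph{main roles} have no perturbed rounds. Main role $G$ uses plan $G$ and never switches. Main role $B$ uses plan $B$ and switches as soon as both plans are rejected. The \emph{auxiliary roles} comprise all choices of plan and perturbations, with one of the following rules: never switch, or switch at the start of a designated round if plan $G$ has been rejected by then.

We call the behavior described so far the \emph{script}. A player will follow it unless her signals fit no behavior of her opponent. Let $\nu_i^l$ be her signal frequency in the play periods of round $l$, and put
\[
c_i^l=\min_{\alpha_j}\KL\big(\nu_i^l\,\|\,p_i(\cdot|a_i,\alpha_j)\big),
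\]
where $\alpha_j$ ranges over mixed actions. In a perturbed round put $c_i^l=0$. After the bits of round $l$ have been spoken, she becomes \emph{free} if $c_i^1+\dots+c_i^l>\bar cL$. Until then she is \emph{bound}.

\medskip
\noindent\textbf{Transfers}

\medskip
As $T\to\infty$ with the other parameters fixed, call a quantity \emph{moderate} if it is $e^{O(\sqrt T)}$ and \emph{negligible} if it is $e^{-\Omega(T)}$. Let $\bar g$ bound $|\hat g_i|$, and put $J=(\bar g+3\mu)N$. The transfer $t_i$ to player $i$ is a function of $j$'s data. It has five parts.

\emph{Compensation.} This is $-\sum\hat g_i$, summed over the block.

\emph{Jump.} In main role $G$ this is $-J$ if $j$ becomes free or if $\sum_{\rm play}\hat g_i<3\mu N$. In main role $B$ it is $+J$ if $j$ becomes free. Otherwise it is $0$.

\emph{Offset.} Let $X$ indicate that $j$'s role is not main role $x_j$, and let $EX$ be its mean under the script. The offset is $-2J(X-EX)$ if $x_j=G$, and $+2J(X-EX)$ if $x_j=B$.

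\emph{Tests.} There is a weighted test in each period of the link and the block in which $j$ is bound. The tests are of three kinds.
\begin{itemize}
\item[(a)] During dice and during $j$'s announcement, the test is $\chi_0-1$. When $i$ speaks in the link, it is $\chi_0+\chi_1-1$. These tests have weight $1$.
\item[(b)] In the remaining periods, except those in (c), her action is a function of boundedly many of her dice and previously spoken bits. For each possible value of these, multiply the corresponding functions $Y$, the estimators of the indicators of the dice outcomes, and $\chi_a-1$, where $a$ is the action then prescribed. The test is the sum of these products.
\item[(c)] When she speaks a bit about (\ref{reject}), the test is $S(\chi_1-\chi_0)$. To form $S$, take each possible value of her bits spoken before the round. Multiply the corresponding functions $Y$ by the period-by-period estimator of the left side of (\ref{reject}) minus $\theta_T$, computed for the base action these bits imply. Use $-1$ instead if they imply a perturbed round. Sum these products and rescale by a power of $T$. For $i=2$, also multiply by the veils of player 1's slots about this round.
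\end{itemize}
Divide the periods of kinds (b) and (c) into \emph{levels}. Her announcement forms one level, as do the play periods of each round. Every other such period is a level by itself. The number of levels does not depend on $T$. In chronological order, the levels get weights $\Lambda^{-1},\Lambda^{-3},\Lambda^{-4},\dots$, the first being her period as listener in the link. Let $D=\Lambda^{-2}$, and let $\kappa$ be the last weight divided by $\Lambda$. The unweighted tests are moderate. We take $\Lambda$ moderate, and large relative to the finitely many moderate bounds below that do not involve it.

\emph{Tie-breakers.} In each period $t$ from round $0$ on in which $j$ is bound, he adds $\sum_a\zeta_t(a)\chi_a$. The constants $\zeta_t(a)\in[0,\kappa]$ are chosen at the end of this section.

\medskip
\noindent\textbf{Parameters}

\medskip
Let $\rho=1-\up$ and $C_0=\log(1/\up)$. The number $C_0$ bounds all the divergences we use. Choose the parameters in the following order.
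\begin{enumerate}
\item Take $\bar c,\theta>0$ with $\bar g\sqrt{2(\bar c+\theta)}<\mu$ and $\xi:=[\bar c-\rho(\bar c+\theta)]/5>0$. Take $\theta$ small enough that each action is rejected by some constant signal sequence, which is possible by (M3).
\item Take $\beta$ small and then $k$ large. Suppose (\ref{reject}) holds in a round. If $j$ perturbs $a_j$ to $a_j'$ at that position, the likelihood of $i$'s signals is multiplied by $\prod_\tau(1+\beta_\tau Z_\tau)$. Here $Z_\tau$ is the summand in (\ref{reject}) and $\beta_\tau/\beta$ is as close to $1$ as we wish. Since $|Z_\tau|\le1/\up$ and $\log(1+z)\ge z-z^2$ near $0$, we can ensure that
\begin{equation}\label{gain}
\textstyle\prod_\tau(1+\beta_\tau Z_\tau)\ge e^{\beta\theta T/4}.
\end{equation}
\item Take $n$ large, then $R>4C_0n/(\beta\theta)$, then $L$ large. In particular we require $2RC_0\le\xi L$, and that the compensation and kind (a) tests outside play periods total at most $\mu N$ in absolute value.
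\item Take $M$ so large that $2J\,EX\le\mu N$. Finally take $T$ large.
\end{enumerate}

\subsection{Strict Incentives in the Block Game}

In the \emph{block game}, $j$ has a fixed state, while $i$ may speak either bit in the link and then treats that bit as her state. Her payoff $u_i$ is the undiscounted sum of her stage payoffs in the block, plus $t_i$, plus a correction $d_i$ that depends on $j$'s data in the link. Let $I$ be her data before she speaks in the link, and let $b$ be the bit she speaks.

\begin{theorem}\label{block}
There are tie-breakers, pure strategies $\sigma_1,\sigma_2$ and $\eta_0>0$ such that the following hold whenever $\|d_i\|\le D$.
\begin{itemize}
\item[(i)] $t_i+d_i\le0$ if $x_j=G$, and $t_i+d_i\ge0$ if $x_j=B$.
\item[(ii)] For either $x_j$, at every history consistent with $\sigma_i$, any strategy that departs from $\sigma_i$ there loses at least $\eta_0$. The choice between the two bits in the link does not count as a departure.
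\item[(iii)] There is a linear map $\Gamma$, from functions $f(x_j,I,b)$ to functions of $j$'s data in the link, with $E[\Gamma f\mid x_j,I,b]=f$. Under $\sigma$, the function $f_0=E[u_i-d_i\mid x_j,I,b]$ satisfies $\|\Gamma f_0\|\le D/2$.
\item[(iv)] Player $j$'s play in the block depends only on $x_j$ and his data in the block. If his first die shows $0$, it does not depend on $x_j$.
\end{itemize}
\end{theorem}

The proof uses four lemmas, in which $j$ follows the script while he is bound.

Fix $x_j$. The \emph{mass} of an event at a history $h$ of player $i$ is the probability that the event occurs and she receives the signals in $h$, when she takes the actions in $h$. Let $\omega(h)$ be the mass of the event that $j$ is bound. It is positive by (M1). We evaluate payoffs at $h$ by integrating against mass, which only understates conditional losses.

The compensation cancels her stage payoff in expectation in every period, and every other part of the transfer is fixed once $j$ is free. Hence \emph{payoff differences at $h$ do not depend on how $j$ plays when free}. This will let us choose the two players' free behavior separately.

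\begin{lemma}\label{signs}
Part (i) holds.
\end{lemma}

\begin{proof}
Suppose a round does not reject $a_i$, and $j$'s base action in it is $a_j$. Since $\log z\le z-1$,
\begin{equation}\label{fit}
\KL\big(\nu_j^l\,\|\,p_j(\cdot|a_i,a_j)\big)\le c_j^l+\theta .
\end{equation}
The same holds with the players reversed.

Let $j$ have main role $B$ and stay bound. Some plan of $i$ is unrejected in all rounds before his switch, except perhaps the last. In those rounds (\ref{fit}) applies to that plan. After the switch, $\nu_j^l$ is within divergence $c_j^l$ of a distribution under which $\hat g_i$ has mean below $-5\mu$. By Pinsker's and Jensen's inequalities, the average error from replacing frequencies by these distributions is at most $\bar g\sqrt{2(\bar c+\theta)}<\mu$. For $L$ large it follows that $\sum_{\rm play}\hat g_i\le-3\mu N$.

Thus, in main role $x_j$ with no jump, the compensation in play periods has the required sign and size at least $3\mu N$. The remaining terms total at most $2\mu N+1$ in absolute value. In main role $x_j$ with a jump, the jump outweighs everything else. In any other role the offset does.
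\end{proof}

\begin{lemma}\label{tests}
Suppose $i$ has followed the script up to $h$. Leaving out the jump, any strategy that departs from the script at $h$ is worth at least $\kappa\,\omega(h)$ less than the script.
\end{lemma}

\begin{proof}
A test of kind (a) has mean $0$ under compliance and $-1$ otherwise. The other tests, the tie-breakers and $d_i$ total $o(1)$. She can move the expected offset by only $o(1)$, because $J$ is polynomial in $T$ and $j$'s dice are uniform up to $e^{-\Omega(K)}$. So the first failure of a test of kind (a) costs at least half the current mass of a bound opponent, net of all later gains. We may therefore consider only strategies that never fail such a test. These all have the same expected offset.

While bound, $j$ does not act on his signals in her dice or slots, except through his own die within a slot. By Lemma \ref{slot}(a), a test of kind (b) has conditional mean within $e^{-\Omega(K)}$ of $-1\{\text{departure}\}$. This needs only that she followed the script at earlier levels.

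For kind (c), whether $j$ is bound does not yet depend on the round just played. His actions have depended on his play signals in that round only through his bits, and (\ref{veil}) removes this dependence. Before rescaling and veiling, the mean of $S$ is her statistic minus $\theta_T$, or $-1$ in a perturbed round, up to an error $Te^{-\Omega(K)}$. After rescaling, the prescribed bit therefore beats every other action by at least $\omega(h)$.

So a departure at a level of weight $w$ costs at least $w\,\omega(h)/2$ in the current test. The remaining tests of that level can return at most $Te^{-\Omega(K)}w\,\omega(h)$. All other terms that she can still affect total at most a moderate multiple of $w\,\omega(h)/\Lambda$.
\end{proof}

The announcement erases the effect of $i$'s prior belief about $x_j$.

\begin{lemma}\label{tone}
Suppose $i$ has followed the script until round $0$. Given her history and $x_j$, each role of $j$ has probability bounded below independently of $T$. These probabilities differ negligibly between $x_j=G$ and $x_j=B$.
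\end{lemma}

\begin{proof}
The lower bound holds because every role has a face whatever the tone, and by Lemma \ref{slot}(d).

Let $\ell_\alpha$ be the log likelihood of $j$'s announcement under tone $\alpha$. Each of its $T$ terms is $\log[(1-q)p_i(s|0,0)+q\,p_i(s|0,1)]$, with $q$ close to $\alpha/3$, and with $i$'s action listed first. By (M6) this is strictly concave in $q$. For $k$ large there is therefore $c>0$ such that
\[
\ell_3-\ell_2\le z-cT,\qquad \ell_0-\ell_1\le-z-cT,\qquad\text{where }z=\ell_2-\ell_1 .
\]
Tones $1$ and $2$ have prior probabilities that are bounded below and do not depend on $x_j$. If $|z|\le cT/2$, tones $0$ and $3$ are negligible. If $z>cT/2$, tones $0$ and $1$ are negligible. If $z<-cT/2$, tones $2$ and $3$ are negligible. In each case the posterior probability of $\alpha\ge2$ depends negligibly on $x_j$. The law of the role depends on the tone and the state only through this event.
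\end{proof}

\begin{lemma}\label{jump}
Suppose $i$ is bound and has followed the script up to $h$. Under every continuation strategy, the jump still to come is worth at most a negligible multiple of $\omega(h)$. Under the script, its value is negligible relative to $\omega(h)$.
\end{lemma}

\begin{proof}
\emph{Step 1: comparison with auxiliary roles.} Consider any history $h'$ at which $i$ has followed the script, whether or not she is bound. Let $l$ be the last round whose bits have all been spoken. Fix a main role of $j$ and a sequence of base actions for the rounds begun so far.

Let $\lambda$ be the likelihood of her play signals under this sequence. Let $\mathbb Q$ be the conditional law of his play signals, which are independent across periods. Let $U=\{c_j^1+\dots+c_j^l\le\bar cL\}$. By Lemmas \ref{slot}(d) and \ref{tone}, all other periods contribute a common factor, up to ratios bounded independently of $T$. We suppress this factor. The mass of the event that $j$ has this role and sequence, is bound, and has play signals in a set $E$ is then $O(\lambda\,\mathbb Q(E\cap U))$.

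Let $P\subseteq\{1,\dots,l\}$ consist of at most $R$ rounds in which her signals reject his base action. Consider the auxiliary role with the same plan and switching round that perturbs the rounds in $P$, at the positions and actions that witness (\ref{reject}). It follows the same base actions whenever his signals in round $0$ reject plan $G$. That event has $\mathbb Q$-probability at least $e^{-C_0nT}$ and is independent of $U$. He stays bound on an event that contains $U$ and does not involve the rounds in $P$. By (\ref{gain}),
\begin{equation}\label{compare}
\omega(h')\ge\Omega(1)\,\lambda\,\mathbb Q(U)\exp\big(|P|\beta\theta T/4-C_0nT\big).
\end{equation}
If the sequence has no switch, round $0$ is not needed. Then $P$ may contain $0$, and the term $C_0nT$ can be dropped.

\emph{Step 2: past rounds.} Let $a^r$ be the profile of base actions in round $r$, and put $\tilde c^r=\KL(\nu_j^r\|p_j(\cdot|a^r))\ge c_j^r$. We claim that at $h$ the event
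\begin{equation}\label{danger}
j\text{ has a main role, is bound, and }\ \tilde c^1+\dots+\tilde c^l>(\bar c-2\xi)L
\end{equation}
has negligible mass relative to $\omega(h)$. Fix the role and sequence as in Step 1. If at least $R$ of the rounds $1,\dots,l$ reject his base action, the claim follows from (\ref{compare}) with $|P|=R$.

Otherwise, all but at most $2R$ of these rounds are unperturbed by $i$ and do not reject. In each of them, (\ref{fit}) gives $\KL(\nu_i^r\|p_i(\cdot|a^r))\le c_i^r+\theta$. Under $\mathbb Q$, the mean of $\nu_j^r$ is the image of $\nu_i^r$ under the kernel $p(s_j|s_i,a^r)$. This kernel maps $p_i(\cdot|a^r)$ to $p_j(\cdot|a^r)$. It is a mixture of a constant kernel, with weight $\up$, and another kernel. By convexity and data processing, it shrinks divergences by the factor $\rho$.

Hoeffding's inequality now gives $\tilde c^r\le\rho(c_i^r+\theta)+\xi$, except with probability $e^{-c_1T}$, where $c_1>0$ depends only on $p$ and $\xi$. These exceptions are independent across rounds. If there are at most $\xi L/C_0$ of them, then, since $i$ is bound,
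\[
\tilde c^1+\dots+\tilde c^l\le\rho(\bar c+\theta)L+2\xi L+2RC_0\le(\bar c-2\xi)L .
\]
There are more with probability at most $2^L\exp(-c_1\xi LT/C_0)$. For $L$ large this is $O(e^{-(C_0n+1)T})$. In particular $\mathbb Q(U)\ge1/2$, and (\ref{compare}) with $P=\emptyset$ proves the claim.

\emph{Step 3: future rounds.} Let $j$ be bound in a main role, outside (\ref{danger}). The round in progress adds at most $C_0$ to either sum of divergences. Whatever $i$ does, Azuma's inequality puts each later $\nu_j^r$ close to a mixture of the distributions $p_j(\cdot|a_i,a_j^r)$. So $c_j^r\le\xi$ and $j$ stays bound, except with negligible probability. A positive jump requires that he become free, so the first assertion follows.

Under the script we also have $\tilde c^r\le\xi$ in each later round that $i$ does not perturb, except with negligible probability. Hence $\tilde c^1+\dots+\tilde c^L\le\bar cL$. It remains to consider the condition $\sum_{\rm play}\hat g_i<3\mu N$ in main role $G$. If $i$ never switches, Lemma \ref{plans} and Pinsker's inequality exclude it for $L$ large.

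If she switches, some round has rejected plan $G$. Apply (\ref{compare}) at the terminal history $h'$, with $P$ consisting of that round and without the term $C_0nT$. It shows that a bound opponent in main role $G$ has negligible mass relative to $\omega(h')$. The masses $\omega(h')$ sum to at most $\omega(h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
Let $\sigma_i$ follow the script before round $0$. From then on, define it by backward induction as the optimal strategy against $x_j=G$. As noted above, this problem does not involve $j$'s behavior when free.

We choose the tie-breakers during the induction. The future terms of the transfer do not involve the link. They depend on completed groups only through sums over groups. Hence $i$'s problem at $h$, divided by $\omega(h)$, depends only on the following:
\begin{itemize}
\item her data in the first part and in the slots of the block;
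\item the number of times each possible record occurs among the $T$ repetitions of each announcement, and among the completed groups of each round;
\item her data in the current group.
\end{itemize}
These take a moderate number of values. The constant $\zeta_t(a)$ adds exactly $\zeta_t(a)\omega(h)$ to the value of action $a$ in period $t$. By a union bound for a uniformly random $\zeta_t$, we can choose it so that the values of any two actions differ by at least $\kappa_1\omega(h)$ at every such history. Here $1/\kappa_1$ is moderate.

Given $j$'s role, the future terms do not depend on $x_j$. By Lemma \ref{tone}, replacing $x_j=G$ by $x_j=B$ changes the weight of each role by a factor negligibly different from $1$. It therefore changes the value of every continuation strategy by a negligible multiple of $\omega(h)$. So $\sigma_i$ is optimal against both states from round $0$ on, with margin $\kappa_1\omega(h)/2$.

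By Lemmas \ref{tests} and \ref{jump}, at a history where $i$ is bound and has followed the script, the script beats every strategy that departs from it there by at least $\kappa\,\omega(h)/2$. Thus $\sigma_i$ follows the script while she is bound, as was assumed of $j$. There are finitely many histories, so (ii) holds. Part (iv) is clear from the construction.

For (iii), $I$ consists of $i$'s signals during a die and, for $i=2$, her data as listener in the first slot. By (M2) and Lemma \ref{slot}(b), $j$ has an estimator of $f(x_j,\cdot,b)$. Multiply it by $\chi_b$ in the period in which she speaks, and sum over $b$. This defines $\Gamma$, which has moderate norm.

Finally, under both the script and $\sigma_i$, the offset and the first level have mean zero. The tests of kind (a) have mean zero under the script, and nonpositive mean under $\sigma_i$. Since $\sigma_i$ does at least as well as the script, Lemma \ref{jump} shows that $\|f_0\|$ is at most a moderate multiple of $\Lambda^{-3}$ plus a negligible term. Hence $\|\Gamma f_0\|\le D/2$.
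\end{proof}

\section{Uniformly Strict Folk Theorem}

\begin{theorem}\label{folk}
Suppose that monitoring is regular and the stage game has cross effects.
\begin{itemize}
\item[(a)] For every $v\in\mathrm{int}\,V^*$ and $\epsilon>0$, there are a profile $\sigma$ of pure finite automata, $\eta>0$ and $\underline\delta<1$ with the following properties. The profile is an $\eta$-uniformly strict equilibrium for all discount factors $\delta_1,\delta_2\in(\underline\delta,1)$ and all stage payoffs in a neighborhood of $g$. Under $g$, its payoff is within $\epsilon$ of $v$.
\item[(b)] For every compact $C\subset\mathrm{int}\,V^*$, there are $\eta>0$ and $\underline\delta<1$ such that $C\subseteq E^\eta(\delta)$ for all $\delta\in(\underline\delta,1)$.
\end{itemize}
\end{theorem}

Fix $v$ and the objects of Theorem \ref{block}. The proof delivers the transfer $t_i+d_i$ by changing the probability that $j$'s next state is $G$.

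\medskip
\noindent\textbf{Hearings}

\medskip
A \emph{hearing} is a public sequence of slots with three parts. First, the players \emph{disclose} some earlier \emph{items}, each of which is a slot or a block. Second, each computes her new state, a publicly specified Boolean function of her own disclosed data. She does this by speaking further bits, each a function of at most two bits she has already spoken in the hearing. Third, they speak the new states in a link.

We will disclose only slots of the hearing that has just ended, or the last block together with the most recent link. No item is disclosed twice. Between the end of a slot and its disclosure, no player acts on her signals in that slot. During blocks this follows from Theorem \ref{block}(iv).

To disclose a slot, its speaker goes first. By Lemma \ref{slot}(c), a generic function $y$ of the listener's data has a conditional mean that identifies her data. For each midpoint $z$ between consecutive values of this mean, she speaks the bit that says whether the mean exceeds $z$. Call $y-z$ the \emph{key} of this bit. The listener then speaks a binary code of his data. The key of each of his bits is the estimator, from Lemma \ref{slot}(b), of the function that equals $1$ if the bit is $1$ and $-1$ otherwise.

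To disclose a block, player 1 goes first. Let $F$ be the event that the opponent's first die shows $0$. By Lemma \ref{distinct} and Theorem \ref{block}(iv), a player's belief about the opponent's data in the block, conditional on $F$, identifies her own data in the block and does not depend on his state. Each player speaks threshold bits as above for this conditional belief, with keys $(y-z)1_F$. By (M1), the probability of $F$ given her history is bounded below.

In both cases, multiply the keys of the second player by the veils of the slots in which the first has just disclosed the item.

\begin{lemma}\label{hearing}
There are constants $n^*,c,\bar y>0$ such that each period $t$ of each hearing has a test $y_t$ for player $i$, with $|y_t|\le\bar y$ and the following properties.
\begin{itemize}
\item[(a)] It is a function of $j$'s data in at most $n^*$ slots of the same hearing.
\item[(b)] If $i$ has complied so far, the prescribed action gives it a conditional mean at least $c$ higher than any other action does.
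\item[(c)] Her actions after period $t$ do not affect it.
\end{itemize}
\end{lemma}

\begin{proof}
For a disclosure bit, take its key times $\chi_1-\chi_0$. The conditional mean of the key is positive if the prescribed bit is $1$ and negative if it is $0$. It is bounded away from zero whatever she believes about $j$'s state and earlier bits. For the player who goes second, this uses (\ref{veil}). For all other periods, including those in which she speaks her new state, use the unweighted tests of kinds (a) and (b) from Section 3.2, each requiring the one prescribed action. This gives (b).

The key depends on $j$'s data in the item, which he speaks in the same hearing. So the test can be computed from the slots in which he discloses that item, which also supply the veils, and from the current slot. Every other test involves at most three slots. This gives (a), with $n^*$ independent of how many items are disclosed. Part (c) holds because $j$'s disclosure bits are fixed before the hearing starts. There are finitely many forms of test, so $c$ and $\bar y$ are uniform.
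\end{proof}

There are three kinds of hearing. Let $\bar t=\max_i\|t_i\|+D$, and fix $w\in(0,1)$ with $2\bar yw/(1-w)\le c/2$.

\begin{itemize}
\item An \emph{opening} discloses nothing and sets both states to $G$.
\item An \emph{audit} discloses the last block and the most recent link. The device draws the Boolean function that gives $j$'s new state. Its values are independent across arguments, with mean
\begin{equation}\label{phi}
x_j+(t_i+d_i)/\bar t .
\end{equation}
This lies in $[0,1]$ by Theorem \ref{block}(i).
\item In a \emph{review} of a hearing, the device draws a player $i$ and a period $t$ of that hearing uniformly. The slots on which $y_t$ depends are disclosed. The device draws the function that gives $j$'s new state in the same way, with mean $1/2+w^ty_t/(2\bar y)$. Player $i$'s new state is $B$.
\end{itemize}

A review discloses at most $n^*$ slots, even if it reviews another review. So there are only finitely many hearings, and their lengths are bounded. This ends the regress described in the Introduction. By Lemma \ref{hearing} and the choice of $w$, there is $c'>0$ with the following property.

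\begin{quote}
$(*)$ If $i$ first departs during a hearing, then, whatever she does later, the probability that $j$'s state is $G$ after a review of that hearing falls by at least $c'$.
\end{quote}

\noindent\textbf{The Strategies}

\medskip
Play is divided into \emph{cycles}, each starting with an opening. After each hearing, the device ends the cycle with probability $\gamma$, calls a review of that hearing with probability $\gamma$, and otherwise starts an \emph{epoch}. In an epoch the players repeat the block of Theorem \ref{block}, keeping the states and the link of the last hearing. After each block the device calls an audit with probability $\pi$, which ends the epoch.

This defines finite automata $\sigma$, given $\gamma,\pi,d_1,d_2$. The lengths of all phases are independent of play. Put
\[
H=\frac{\bar t}{\pi(1-2\gamma)} .
\]
We take $\gamma$ small, and then $\pi$ small. The constants in $O(\cdot)$ below do not depend on $\gamma$, $\pi$, $d_i$ or the strategies.

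We first use undiscounted sums of stage payoffs within a cycle. In the \emph{truncated game}, play stops when the next epoch is about to start, and $i$ then receives $Hx_j$. If the cycle ends first, she receives nothing more.

\begin{lemma}\label{trunc}
In the truncated game, a first departure during a hearing loses at least $1$.
\end{lemma}

\begin{proof}
Let $x_j'$ be $j$'s state at the end of the hearing, and let $x_j''$ be his state after a review of it. Hearings have bounded length, so under any strategy her expected remaining payoff is
\begin{equation}\label{value}
(1-2\gamma)H\,E[x_j']+\gamma H\,E[x_j'']+O(\gamma^2H+1).
\end{equation}
She cannot affect $x_j'$ during the hearing. By $(*)$, a departure loses at least $\gamma Hc'-O(\gamma^2H+1)$. This exceeds $1$ when $\gamma$ is small and then $\pi$ is small.
\end{proof}

\begin{lemma}\label{epoch}
The corrections $d_1,d_2$ can be chosen so that the following holds. Consider a link followed by an epoch, truncated at the start of the next epoch, and leave out the stage payoffs in the link. For either $x_j$, and with either bit in the link, $\sigma_i$ is optimal at every history consistent with it. Its value at the start is $Hx_j$. A first departure during a block loses at least $\eta_0/2$.
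\end{lemma}

\begin{proof}
Her expected payoff is $\sum_{r\ge1}(1-\pi)^{r-1}E[B_r]$. Here $B_r$ is her total stage payoff in the $r$th block, plus $\pi$ times her truncated payoff from an audit of that block. By (\ref{phi}) and (\ref{value}),
\[
B_r=u_i+\pi Hx_j+e,\qquad e=O(\gamma+\pi),
\]
under any strategy. By Theorem \ref{block}(iv), given $x_j$, the earlier blocks carry no information about $j$'s data in the link or in block $r$. So each term is the payoff in one block game, up to $e$.

Under $\sigma$, the function $f_1=E[e\mid x_j,I,b]$ is continuous in $(d_1,d_2)$, because the corrections affect only the probabilities (\ref{phi}). For $\gamma$ and $\pi$ small, Theorem \ref{block}(iii) shows that the map
\[
d_i\longmapsto-\Gamma(f_0+f_1),\qquad i=1,2,
\]
sends $\{\|d_1\|,\|d_2\|\le D\}$ into itself. Take a fixed point, by Brouwer's theorem. Then $E[B_r\mid x_j,I,b]=\pi Hx_j$. So the value is $Hx_j$, and the choice of bit in the link does not affect it.

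Take $\gamma$ and $\pi$ so small that $|e|\le\eta_0/4$. By Theorem \ref{block}(ii), any other departure in the link lowers every term, and a first departure in block $r$ lowers $E[B_r]$ by at least $\eta_0/2$. By Lemma \ref{trunc}, compliance is optimal in an audit that follows a compliant link and block. Hence no strategy raises any term above its value under $\sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{folk}]
We first remove the truncation. Consider an epoch whose link has not yet begun. Replace the terminal payment $Hx_j$ by that epoch and what follows it, truncated at the start of the next one. By Lemma \ref{epoch}, this leaves the payoff from $\sigma_i$ unchanged and raises the payoff from no strategy. Repeat the replacement. The remainder tends to zero, because the length of a cycle has an exponential tail.

So, in undiscounted payoffs within a cycle, a first departure outside a link loses at least $\eta_1=\min\{1,\eta_0/2\}$. Now consider a first departure during a link. By Lemma \ref{epoch}, it cannot raise her payoff on the branch where an epoch follows. By Lemma \ref{trunc}, it loses at least $1$ in the remaining terms. The bound $\eta_1$ therefore holds at every history consistent with $\sigma_i$.

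The remaining length of a cycle has a uniformly bounded second moment. Discounting by $\delta_i$ and perturbing the stage payoffs by at most $\epsilon'$ thus changes any conditional payoff within the cycle by at most $C'(1-\delta_i+\epsilon')$. The constant $C'$ does not depend on the history or the strategy. For $\delta_i$ near $1$ and $\epsilon'$ small, a first departure still loses at least $\eta=\eta_1/2$ within the cycle. The opponent starts each cycle afresh, so nothing can be recovered in later cycles. Hence $\sigma$ is an $\eta$-uniformly strict equilibrium.

Recall that $v$ was normalized to $0$. The expected total payoff in a cycle is $O(H)$. A cycle has on average $(1-2\gamma)/\gamma$ epochs, each with on average $1/\pi$ blocks. By the renewal-reward theorem, the long-run average payoff is $O(H\pi\gamma)=O(\gamma)$. Taking $\gamma$ small and the discount factors close to $1$ proves (a).

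For (b), cover $C$ by the interiors of finitely many triangles with vertices in $\mathrm{int}\,V^*$. Apply (a) to the vertices, with $\epsilon$ so small that $C$ stays in the convex hull of the resulting payoffs. An initial public lottery over these finitely many profiles then attains each point of $C$.
\end{proof}

\section{Discussion}

\textbf{The Role of Correlation}

\medskip
Some correlation is necessary, by the argument of Matsushima \cite{m1}. Suppose signals are conditionally independent and have full support. If play in a strict pure equilibrium has so far depended only on the public device, then a player's signals say nothing about her opponent's. Her unique best reply is the same after all of them. By induction, play never depends on signals, so it is a stage-game Nash equilibrium in every period. Theorem \ref{folk} shows that this conclusion is not generic: regular monitoring structures come arbitrarily close to conditional independence.

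\medskip
\noindent\textbf{The Size of the Margin}

\medskip
Our $\eta$ does not depend on the history or the discount factor. It does depend on $p$ and on the compact set $C$, and the construction makes it very small. With cheap talk, \cite{mop} give conditions under which one prescribed $\eta$ works throughout the interior of $V^*$. We make no such claim.

\medskip
\noindent\textbf{Remaining Assumptions}

\medskip
Theorem \ref{folk} does not contain the theorem of \cite{su}, which needs no public randomization. We use the device to time audits and to select one test for review, and this selection keeps reviews bounded. We also use equal numbers of signals, so that estimators exist in both directions. Cross effects allow each player to follow her plan without learning the other's state. We leave open whether these three assumptions can be dropped.

\section*{Appendix}

\textbf{Proof of Lemma \ref{generic}}

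\medskip
\begin{proof}
Condition (M1) is open and has full measure. Each other condition asks that finitely many matrices have full rank or that finitely many polynomials be nonzero. So it suffices to satisfy each requirement separately at one point of the affine space of monitoring structures. For (M2), take $p(\cdot|a)$ proportional to the identity. The requirements in (M3), (M4) and (M6) can be met because $m\ge|A_i|\ge2$. For (M5), take $p(\cdot|0,0)$ and $p(\cdot|0,1)$ proportional to the identity. The determinant is then a nonzero multiple of $\det[p(\cdot|1,1)-p(\cdot|1,0)]$. This difference can be an invertible diagonal matrix with trace zero.

Now let $\mathrm{int}\,V^*\ne\emptyset$. Player $i$'s payoff must depend on $a_j$, since otherwise her minmax payoff is her highest payoff. So $\Delta_j$ contains a vector $e^j$ with $e^j_i>0$. If $\Delta_1=\mathbb R^2$, replace $e^1$ by $(0,z)$ with $z$ large to obtain cross effects. The case $\Delta_2=\mathbb R^2$ is symmetric. Otherwise $\Delta_1$ and $\Delta_2$ are lines, and they are distinct because the feasible set has an interior point. Every difference $g(a_1,a_2)-g(a_1',a_2)-g(a_1,a_2')+g(a_1',a_2')$ lies in both, so it vanishes. Hence $g$ is additive.
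\end{proof}

\noindent\textbf{Proof of Lemma \ref{plans}}

\medskip
\begin{proof}
Since $0$ is interior to the feasible set, it is the payoff of a full-support distribution on $A$. Write $e^1=\sum_r z_r[g(a_1^r,a_2^r)-g(b_1^r,a_2^r)]$ with $z_r\ge0$. For small $\epsilon>0$, remove probability $\epsilon z_r$ from each of $(a_1^r,a_2^r)$ and $(b_1^r,a_2^r)$. Assign the combined probability to the instruction that player 2 plays $a_2^r$, while player 1 plays $a_1^r$ under plan $G$ and $b_1^r$ under plan $B$. Do the same for $e^2$, with the players reversed.

The expected payoff under plans $(x_1,x_2)$ is now $\epsilon(2x_1-1)e^1+\epsilon(2x_2-1)e^2$. By cross effects, its $i$th coordinate is positive if $x_j=G$ and negative if $x_j=B$. Approximate the probabilities by rational numbers, and list the instructions periodically with these frequencies. Both minmax payoffs are negative, so a small enough $\mu$ has the stated properties.
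\end{proof}

\end{document}
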